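\documentclass{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{\deg^{*}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Sparse geometric graphs in high dimension have large dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $p>2$ we construct $n$-point sets in $\ell_p$ on which every
network with fewer than $n\,2^{(\log n)^{c}}$ edges has dilation greater
than $(\log n)^{c}$, where $c=c(p)>0$. As $O(n)$ edges always suffice for
dilation $O(\log n)$, this determines the dilation of near-linear-size
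networks in $\ell_p$ up to the exponent. In Euclidean space we show that
$n(\log n)^{O(1)}$ edges can force dilation
$2^{\Omega(\sqrt{\log\log n})}$. Both bounds allow Steiner points and paths
with any number of edges. They imply that the dilation $\Theta(n/(k+1))$ of
networks with $n-1+k$ edges in fixed dimension $D$ hides a factor that is, for
large $k$, at least $2^{\Omega(\sqrt{\log D})}$ in $\ell_2^D$ and at least
$D^{\Omega(1)}$ in $\ell_p^D$ for $p>2$.
\end{abstract}

\section{Preliminaries and introduction}

Let $S$ be a set of $n$ points in a normed space $X$. A \emph{network} on $S$
is a graph with vertex set $S$ whose edges are weighted by their lengths in
$X$. Its \emph{dilation} is the least $t$ such that any $u,v\in S$ are joined
by a path of length at most $t\|u-v\|$. A network of dilation at most $t$ is a
\emph{$t$-spanner}. A \emph{Steiner network} on $S$ may have finitely many
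further vertices anywhere in $X$; its dilation is still measured on $S$.

How small a dilation can one guarantee with few edges? Write
$\delta_{p,D}(n,k)$ for the supremum, over all $n$-point sets
$S\subset\ell_p^D$, of the least dilation of a network on $S$ with $n-1+k$
edges. Aronov et al.~\cite{aronov} proved that
$\delta_{2,D}(n,k)=\Theta(n/(k+1))$ for $0\le k<n$ and every fixed $D\ge2$.
Their lower bound is planar. Their upper bound uses the spanner of Das and
Heffernan~\cite{dh}, and its constant depends on $D$. This paper is about how
the answer grows with the dimension.

On the side of upper bounds, every $n$-point metric has an
$O(\log n)$-spanner with $O(n)$ edges~\cite{greedy}. Har-Peled, Indyk and
Sidiropoulos~\cite{his} showed that Euclidean point sets of any dimension have
$O(t)$-spanners with $\widetilde O(n^{1+1/t^2})$ edges, and hence spanners of
near-linear size and dilation $O(\sqrt{\log n})$. See~\cite{fn,kp25} for other
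$\ell_p$ spaces.

Lower bounds have been harder to find. Andoni and Zhang~\cite{az} treat
dilation close to one. For larger $t$, a bound of $n^{1+\Omega(1/t^2)}$ edges
is known when all paths must have at most two edges~\cite{his}. Krauthgamer
and Petruschka~\cite{kp26} recently extended that bound to Steiner networks,
and related spanners with few hops to general ones. Without a restriction on
paths, the usual hard instances are graphs of large girth, and these are far
from Euclidean~\cite{lmn}. Arzhantseva, Guentner and \v{S}pakula~\cite{ags}
and Ostrovskii~\cite{ost} found graphs of large girth that embed well in
$\ell_1$, but their size is doubly exponential in the girth. Such graphs show
that $O(n)$ edges can force dilation $\Omega(\sqrt{\log\log n})$. We know of no
stronger published bound for networks of linear size.

\paragraph{Our results.}
We begin with Euclidean space. For $2\le t\le 2^{c\sqrt{\log\log n}}$ we give
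$n$ points in dimension $O(\log n)$ on which dilation $t$ requires
$n\,2^{(\log n)^{c/\log t}}$ edges (Theorem~\ref{thm:two}). In particular,
$n(\log n)^{O(1)}$ edges can force dilation $2^{\Omega(\sqrt{\log\log n})}$,
which exceeds every power of $\log\log n$.

For each $p>2$ we obtain a power of $\log n$: there are $n$ points in $\ell_p$
on which even dilation $(\log n)^c$ requires $n\,2^{(\log n)^c}$ edges
(Theorem~\ref{thm:p}). So in these spaces the worst-case dilation of
near-linear-size networks is $(\log n)^{\Theta(1)}$, as it is in general
metrics. We fall short of this conclusion for $p=2$.

We then return to networks with $n-1+k$ edges. With $L=\min\{D,\log k\}$,
Theorem~\ref{thm:k} gives
\[
\delta_{2,D}(n,k)\ge 2^{\Omega(\sqrt{\log L})}\cdot\frac nk,
\qquad
\delta_{p,D}(n,k)\ge L^{\Omega(1)}\cdot\frac nk\quad(p>2).
\]
The factor in front of $n/k$ is never more than $O(\log k)$.

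All these bounds come from small graphs of large girth that are placed in $X$
so that nearby points are nearby in the graph. Several ingredients are
borrowed. Lemma~\ref{lem:steiner} is a homological form of the argument for
Steiner trees in~\cite{aronov}. Our graphs are quotients of the covers
of~\cite{ags,ost}, which record the parity with which a walk has used each
edge; the main work is to compress that record. For $p=2$ we compress with
Reed--Muller codes, as in the short code of Barak et al.~\cite{short}; the
link between locally testable codes and embeddings is due to Gopalan, Vadhan
and Zhou~\cite{gvz}. For $p>2$ we use tables of values of polynomials and
decode them from power sums. That technique comes from OpenAI's hardness proof
for the closest vector problem~\cite{cvp}, and Hair and Sahai~\cite{hs} have
exploited the condition $p>2$ for the shortest vector problem. What we need of
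this technique is proved below.

\paragraph{Notation and terminology.}
Logarithms are binary. We identify a finite set with its indicator vector over
$\F_2$, so that $+$ is symmetric difference. A walk is identified with the sum
of its edges. The \emph{boundary} $\partial y$ of an edge set $y$ is the set of
vertices of odd degree in $y$. The edge sets with empty boundary form the
\emph{cycle space} of a graph $G$, whose dimension we denote by $\beta(G)$. We
often use that a forest with boundary $b+b'$ is a path from $b$ to $b'$, and is
empty if $b=b'$ (isolated vertices are ignored).

\section{Lower bounds from thick graphs}

A finite graph $G$ with a map $\varphi\colon V(G)\to X$ is
\emph{$\tau$-thick} if there is an integer $\rho\ge1$ such that
\begin{enumerate}
\item $\|\varphi(u)-\varphi(v)\|\le1$ for every edge $uv$,
\item the girth of $G$ exceeds $3\rho$, and
\item any $u,v$ with $\|\varphi(u)-\varphi(v)\|\le\tau$ are joined in $G$ by a
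  path with at most $\rho$ edges.
\end{enumerate}
A union of translates of a $\tau$-thick graph, placed far apart, is
$\tau$-thick. If we compose $\varphi$ with a map that multiplies each distance
by a factor in $[1/2,1]$, the graph remains $(\tau/2)$-thick.

\subsection{Steiner networks}

A network of small dilation has to reproduce every cycle of a thick graph.

\begin{lemma}\label{lem:steiner}
Let $(G,\varphi)$ be $\tau$-thick with $\tau\ge8$, and let $s\ge1$ be an
integer. For each edge $uv$, divide the segment $\varphi(u)\varphi(v)$ into
$s$ equal parts. Let $S$ be a finite set that contains the endpoints of all
these parts. Then every Steiner network on $S$ of dilation at most $s\tau/8$
has at least $|S|-1+\beta(G)$ edges.
\end{lemma}

\begin{proof}
Let $H$ be such a network. We may assume that $H$ is connected, so it suffices
to prove $\beta(H)\ge\beta(G)$.

Call two vertices $u,v$ of $G$ \emph{close} if
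$\|\varphi(u)-\varphi(v)\|\le\tau$. In that case let $[u,v]$ be the unique path
between them with at most $\rho$ edges. If $u,v,w$ are pairwise close, then
\begin{equation}\label{eq:tri}
[u,v]+[v,w]=[u,w],
\end{equation}
because the sum of the three paths lies in the cycle space and has at most
$3\rho$ edges.

For each vertex $w$ of $H$, choose a vertex $\pi(w)$ of $G$ whose image is
nearest to $w$. Define a linear map $\Pi\colon\F_2^{E(H)}\to\F_2^{E(G)}$ by
$\Pi(ww')=[\pi(w),\pi(w')]$ if $\pi(w)$ and $\pi(w')$ are close, and
$\Pi(ww')=0$ otherwise.

Consider an edge $e=uv$ of $G$. Consecutive division points of its segment are
at distance at most $1/s$, so $H$ joins them by a path of length at most
$\tau/8$. Together these paths form a walk $W_e$ from $\varphi(u)$ to
$\varphi(v)$. Each vertex $w$ of $W_e$ is within $1+\tau/8\le\tau/4$ of
$\varphi(u)$, and therefore $\varphi(\pi(w))$ is within $\tau/2$ of
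$\varphi(u)$. Thus $u$, $v$ and all these vertices $\pi(w)$ are pairwise close.
Writing $\hat u=\pi(\varphi(u))$ and $\hat v=\pi(\varphi(v))$, we get
from~\eqref{eq:tri} that
\[
\Pi(W_e)=[\hat u,\hat v]=[\hat u,u]+e+[v,\hat v].
\]
If $Z$ is in the cycle space of $G$, then $\sum_{e\in Z}W_e$ is in the cycle
space of $H$. Its image under $\Pi$ is $Z$, since each term $[\hat u,u]$ occurs
an even number of times. Hence $\beta(H)\ge\beta(G)$.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $X$ contains a $\tau$-thick $d$-regular graph with $\nu$ vertices,
where $\tau\ge8$ and $d\ge16$.
\begin{enumerate}
\item[(a)] For every $n\ge\nu$ there is an $n$-point set on which every Steiner
  network of dilation at most $\tau/8$ has at least $nd/4$ edges.
\item[(b)] Whenever $\nu d\le k<n$, there is an $n$-point set on which every
  Steiner network with at most $n-1+k$ edges has dilation greater than
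  $\tau n/(40k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts $G$ is a union of distant copies of the given graph. We apply
Lemma~\ref{lem:steiner}, adding arbitrary points to make $|S|=n$.

For (a), take $\lfloor n/\nu\rfloor$ copies and $s=1$. Then $G$ has at least
$n/2$ vertices, so $n-1+\beta(G)\ge n-1+(n/2)(d/2-1)\ge nd/4$.

For (b), note that a copy has $\nu d/2\le k/2$ edges. So we can choose the
number of copies so that $2k\le|E(G)|\le3k$. As $|V(G)|\le|E(G)|/8$, we have
$\beta(G)\ge7k/4>k$. Let $s=\lceil n/(5k)\rceil$. The number of division
points, including vertices, is at most $3k/8+3k(s-1)<3n/8+3n/5<n$.
\end{proof}

\subsection{Covers}

We obtain thick graphs by recording, along a walk in a base graph $B$, a
linear function of the edges used.

\begin{lemma}\label{lem:cover}
Let $B$ be a $d$-regular graph of girth greater than $3\rho$, and let
$\sigma\colon\F_2^{E(B)}\to Q$ be a linear map to a finite vector space over
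$\F_2$. Let $\psi\colon Q\to X$ be such that $\|\psi(\eta)-\psi(\eta')\|$
depends only on $\eta+\eta'$, and put $N(y)=\|\psi(\sigma(y))-\psi(0)\|$.
Suppose that $N(e)\le1$ for every edge $e$, and that
\begin{enumerate}
\item[$(*)$] whenever $\partial y=b+b'$ and $N(y)\le\tau$, there is a path $P$
  in $B$ from $b$ to $b'$ with at most $\rho$ edges and $\sigma(P)=\sigma(y)$.
\end{enumerate}
Then $X$ contains a $\tau$-thick $d$-regular graph with at most
$|V(B)|\cdot|Q|$ vertices.
\end{lemma}

\begin{proof}
On $V(B)\times Q$, join $(b,\eta)$ to $(b',\eta+\sigma(bb'))$ for every edge
$bb'$ of $B$. Let $G$ be one connected component, and put
$\varphi(b,\eta)=\psi(\eta)$. The projection to $B$ is a bijection on every
neighborhood. Hence $G$ is $d$-regular and its girth is at least that of $B$.
Its edges have length at most $1$.

A walk in $G$ from $(b,\eta)$ to $(b',\eta')$ projects to an edge set $y$ with
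$\partial y=b+b'$ and $\sigma(y)=\eta+\eta'$. The images of the two vertices
are at distance $N(y)$. If this is at most $\tau$, lift the path $P$ of $(*)$,
starting at $(b,\eta)$. The lift ends at $(b',\eta+\sigma(P))=(b',\eta')$.
\end{proof}

\section{Constructing thick graphs}

\subsection{The Euclidean case, $p=2$}

A set $y\subset\F_2^m$ \emph{annihilates degree $i$} if
$\sum_{x\in y}\Phi(x)=0$ for all polynomials $\Phi$ over $\F_2$ of degree at
most $i$. These sets form a Reed--Muller code $C_i$. A nonempty set in $C_i$
has at least $2^{i+1}$ elements. Indeed, in a smaller set one can isolate a
point by a product of at most $i$ affine functions, passing each time to the
smaller side of a hyperplane that splits the remaining points.

We use three published results.
\begin{itemize}
\item Lazebnik and Ustimenko~\cite{lu}: for odd $\kappa\ge3$ and a prime power
  $q$, there is a $q$-regular bipartite graph $D(\kappa,q)$ of girth at least
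  $\kappa+5$. Both sides are copies of $\F_q^\kappa$, and $u$ is adjacent to $v$
  exactly when a system of equations of the form $v_i-u_i=u_{i'}v_{i''}$ holds.
\item Bhattacharyya et al.~\cite[Theorem~1]{bkssz}: there is an absolute
  constant $\eps_1\in(0,1/2]$ with the following property. Let $1\le j\le m-2$,
  let $y\subset\F_2^m$ have Hamming distance $w$ from $C_j$, and let $A$ be a
  uniformly random affine subspace of codimension $j$. Then
  \begin{equation}\label{eq:rm}
  \Pr[\,|y\cap A|\text{ is odd}\,]\ge\min\{w/2^{j+1},\ \eps_1\}.
  \end{equation}
  This is their theorem for degree $m-j-1$, since $C_j$ consists of the
  polynomials of degree at most $m-j-1$.
\item Johnson and Lindenstrauss~\cite{jl}: any $\nu$ Euclidean points can be
  mapped to dimension $O(\log\nu)$ so that each distance is multiplied by a
  factor in $[1/2,1]$.
\end{itemize}

\begin{lemma}\label{lem:two}
For integers $j\ge2$ and $h\ge4$, put $M=(2^{j+2}h)^{j+1}$. Euclidean space of
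dimension $O(M)$ contains a $2^h$-regular graph with at most $2^M$ vertices
that is $\frac14\sqrt{\eps_12^j}$-thick.
\end{lemma}

\begin{proof}
Let $\kappa=2^j+1$, $B=D(\kappa,2^h)$ and $\rho=2^{j-2}$. Fix a basis of
$\F_{2^h}$ over $\F_2$ and write an edge as the concatenation of its endpoints.
Then $E(B)$ is a subset of $\F_2^m$, where $m=2\kappa h\le2^{j+2}h$. It is the
common zero set of polynomials of degree at most two over $\F_2$.

Let $Q$ be the space of all subsets of $\F_2^m$ modulo $C_j$, and let $\sigma$
be the quotient map. Since $\dim Q=\sum_{i\le j}\binom mi$, we have
$|V(B)|\cdot|Q|\le2^M$. The indicator function of an affine subspace $A$ of
codimension $j$ has degree $j$, so the parity of $|y\cap A|$ depends only on
$\sigma(y)$. Let $\psi(\sigma(y))$ be the real $0/1$ vector of all these
parities, scaled so that
\[
N(y)^2=2^j\Pr[\,|y\cap A|\text{ is odd}\,].
\]
Then $N(e)=1$ for every edge $e$.

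We verify $(*)$ for $\tau=\frac12\sqrt{\eps_12^j}$. Suppose that
$y\subset E(B)$, $\partial y=b+b'$ and $N(y)\le\tau$. By~\eqref{eq:rm} there is
a set $P\subset\F_2^m$ with $y+P\in C_j$ and $|P|\le\eps_12^{j-1}\le\rho$.

First, $P$ consists of edges. Let $\Psi$ be one of the polynomials defining
$E(B)$. For every $\Phi$ of degree at most $j-2$,
\[
\sum_{x\in P}\Psi(x)\Phi(x)=\sum_{x\in y}\Psi(x)\Phi(x)=0.
\]
So $\{x\in P:\Psi(x)=1\}$ annihilates degree $j-2$. It has fewer than
$2^{j-1}$ elements, and is therefore empty.

Second, $\partial P=b+b'$. Consider polynomials that depend only on the left
endpoint of an edge. They show that the left vertices in
$\partial P+\partial y$ annihilate degree $j$. There are at most
$\rho+2<2^{j+1}$ such vertices, so there are none. The same holds on the right.

Finally, $P$ has fewer edges than the girth of $B$, so it is a forest, and
hence a path from $b$ to $b'$. Now apply Lemma~\ref{lem:cover} and reduce the
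dimension by~\cite{jl}.
\end{proof}

\begin{theorem}\label{thm:two}
There is a constant $c>0$ such that, whenever
$2\le t\le2^{c\sqrt{\log\log n}}$, there is a set of $n$ points in Euclidean
space of dimension $O(\log n)$ on which every Steiner network of dilation at
most $t$ has at least $n\,2^{(\log n)^{c/\log t}}$ edges.
\end{theorem}

\begin{proof}
Let $j$ be the least integer with $\frac14\sqrt{\eps_12^j}\ge8t$, so that
$j=O(\log t)$. If $c$ is small enough, then
$(\log n)^{1/(2j+2)}\ge2^{j+5}$. Consequently
\[
h:=\left\lfloor(\log n)^{1/(j+1)}/2^{j+2}\right\rfloor
\ge(\log n)^{1/(2j+2)}+2\ge4 .
\]
In Lemma~\ref{lem:two} we then have $M\le\log n$. Lemma~\ref{lem:count}(a)
gives a set that requires $n2^h/4\ge n\,2^{(\log n)^{1/(2j+2)}}$ edges.
\end{proof}

At the upper end of the range of $t$, the number of edges per point is
$2^{2^{\sqrt{\log\log n}}}$. This exceeds every power of $\log n$.

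\subsection{The case $p>2$}

The Reed--Muller record has quasi-polynomial length in the thickness. For
$p>2$ we replace it by a record of polynomial length. Fix $2<p<\infty$ and an
integer $R\ge2$, and put $m=18R^3$. Let $q$ be the least power of two for which
\begin{equation}\label{eq:q}
\frac q{2R+2}>2R^2m+3R^2mT,
\qquad\text{where }T=\lceil200R^6q^{2/p}\rceil .
\end{equation}
The right-hand side is $O(R^{11}q^{2/p})$. Because $2/p<1$, such a $q$ exists
and is at most $R^C$, with $C$ depending only on $p$.

\paragraph{Algebraic functions.}
Let $K=\F_q(z)$, let $\Kb$ be its algebraic closure, and let $\OO$ be the
integral closure of $\F_q[z]$ in $\Kb$. All valuations $v$ of $\Kb$ are taken
to be trivial on $\F_q$ and normalized by $v(K^*)=\mathbb Z$. Such a valuation
is \emph{infinite} if it extends $-\deg$. Otherwise it is \emph{finite}, and it
extends the order of divisibility by an irreducible polynomial. The ring $\OO$
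consists of the elements on which all finite valuations are nonnegative, and
$\OO\cap K=\F_q[z]$.

Let $\dg\eta$ be the maximum of $-v(\eta)$ over the infinite valuations. Then
$\dg(\eta\eta')\le\dg\eta+\dg\eta'$ and
$\dg(\eta+\eta')\le\max\{\dg\eta,\dg\eta'\}$. A nonzero $\eta\in\OO$ has
$\dg\eta\ge0$, since the product of its conjugates, with multiplicity, is a
nonzero polynomial. It follows that
\begin{equation}\label{eq:deg}
\dg\eta\ge i\qquad\text{for every nonzero }\eta\in z^i\OO .
\end{equation}

\paragraph{The base graph.}
We use a graph of matrices in the manner of Margulis~\cite{margulis}. Put
$\theta=z^{3R^2}$ and
\[
U=\begin{pmatrix}1&\theta\\0&1\end{pmatrix},\qquad
L_a=\begin{pmatrix}1&0\\a\theta&1\end{pmatrix},\qquad
g_a=L_aUL_a .
\]
In characteristic two, $g_a^2=I$. Congruences below are entrywise, modulo
$z^m\OO$.

Define a bipartite graph $\Bb$. Its edges are the triples $(f,f',a)$, where $f$
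and $f'$ are $2\times2$ matrices over $\OO$ whose entries have $\dg\le m-1$,
where $a\in\OO$ has $\dg a\le R-1$, and where
\[
\det f\equiv1,\qquad f'\equiv fg_a .
\]
This edge joins the left vertex $f$ to the right vertex $f'$. Note that also
$f\equiv f'g_a$. We regard an edge as a point of $\Kb^{\,9}$.

Let $B$ be the subgraph formed by the edges in $\F_q[z]^9$. It is
$q^R$-regular, with one edge at each vertex for each polynomial $a$ of degree
less than $R$. It has at most $2q^{4m}$ vertices.

\begin{lemma}\label{lem:girth}
The graph $\Bb$ has no parallel edges and no cycle of length at most $3R$.
\end{lemma}

\begin{proof}
Suppose two edges share a vertex and have the same $a$. Their other endpoints
are congruent, hence equal by~\eqref{eq:deg}, so the edges coincide.

Now consider a cycle of length $l$, with $2\le l\le3R$, that starts at a left
vertex $f$ and has parameters $a_1,\dots,a_l$. By the above, each
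$b_i=a_i+a_{i+1}$ is nonzero. We have $fg_{a_1}\cdots g_{a_l}\equiv f$ and
$\det f\equiv1$, so $g_{a_1}\cdots g_{a_l}\equiv I$. The upper right entry
$\eta$ of this product therefore lies in $z^m\OO$.

Multiplying by a matrix $L_a$ on either side does not change the upper right
entry. Thus $\eta$ is also the upper right entry of
$UL_{b_1}U\cdots L_{b_{l-1}}U$. It is the sum of
$\theta^{2l-1}b_1\cdots b_{l-1}$ and of terms $\theta^i\gamma$, where
$i\le2l-2$ and $\gamma$ is a product of some of $b_1,\dots,b_{l-1}$. Any such
product has $\dg\gamma\le(l-1)(R-1)<3R^2$.

So the first term has $\dg\ge(2l-1)3R^2$ by~\eqref{eq:deg}, while all other
terms have smaller $\dg$. Hence $\eta\ne0$. But $\dg\eta<2l\cdot3R^2\le m$,
which contradicts~\eqref{eq:deg}.
\end{proof}

\paragraph{Tables.}
For $y\subset E(B)$ and $\alpha\in\F_q$, evaluate each edge $e\in y$ at
$z=\alpha$. The \emph{table} $y_\alpha\subset\F_q^9$ is the set of values that
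occur an odd number of times. For a polynomial $\Phi\in\Kb[X_1,\dots,X_9]$ put
\[
\mu_y(\Phi)=\sum_{e\in y}\Phi(e).
\]
If $\Phi$ has coefficients in $\F_q$ and total degree $i$, then $\mu_y(\Phi)$
is a polynomial in $z$ of degree at most $im$, and
\begin{equation}\label{eq:table}
\mu_y(\Phi)(\alpha)=\sum_{\xi\in y_\alpha}\Phi(\xi).
\end{equation}
We will repeatedly use \emph{interpolation}: given $r$ distinct points over a
field, there is a polynomial of degree less than $r$ that is $1$ at a chosen
point and $0$ at the others.

The set $y$ may be exponentially large. The next lemma says that if many of its
tables are small, then its power sums are those of a few edges of $\Bb$.

\begin{lemma}\label{lem:decode}
Suppose that $|y_\alpha|\le R$ for at least $q/2$ values of $\alpha$. Then
there is a set $Y$ of at most $R$ edges of $\Bb$ such that
\begin{equation}\label{eq:Y}
\mu_y(\Phi)=\sum_{x\in Y}\Phi(x)
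\qquad\text{for all $\Phi\in\Kb[X_1,\dots,X_9]$ of degree at most $T$.}
\end{equation}
The coordinates of these edges are separable over $K$, and every
$K$-automorphism of $\Kb$ permutes $Y$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_y$. By linearity it is enough to prove~\eqref{eq:Y} for
monomials. Choose $r\le R$ such that at least $q/(2R+2)$ tables have exactly
$r$ points. If $r=0$, then $\mu(\Phi)$ has more than $Tm$ roots for every
monomial $\Phi$, and $Y=\emptyset$ works. Assume $r\ge1$.

\emph{Finding the points.} Take one table $y_{\alpha_0}$ with $r$ points, and
let $\Phi_1,\dots,\Phi_r$ be interpolating polynomials for it over $\F_q$, of
degree less than $r$. Define $r\times r$ matrices over $\F_q[z]$ by
\[
H=\bigl(\mu(\Phi_i\Phi_j)\bigr)_{i,j},\qquad
H_l=\bigl(\mu(X_l\Phi_i\Phi_j)\bigr)_{i,j}\quad(1\le l\le9).
\]
By~\eqref{eq:table}, $H(\alpha_0)=I$, so $\det H\ne0$. Put $A_l=H^{-1}H_l$. The
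polynomial $\det H$ and the entries of $\adj(H)H_l$ have degree at most
$2R^2m$. Call $\alpha$ \emph{good} if $|y_\alpha|=r$ and $\det H(\alpha)\ne0$.
By~\eqref{eq:q}, more than $3R^2mT$ values are good.

Let $\alpha$ be good, let $y_\alpha=\{\xi_1,\dots,\xi_r\}$, and let
$W=(\Phi_i(\xi_j))_{i,j}$. Then $H(\alpha)=WW^{\top}$ and
$H_l(\alpha)=WD_lW^{\top}$, where the diagonal matrix $D_l$ lists the $l$th
coordinates of the $\xi_j$. So $A_l(\alpha)=W^{-\top}D_lW^{\top}$. Hence the
matrices $A_l(\alpha)$ commute, and for every monomial $\Phi$,
\[
\tr\Phi\bigl(A_1(\alpha),\dots,A_9(\alpha)\bigr)=\sum_j\Phi(\xi_j)
=\mu(\Phi)(\alpha).
\]
Multiply the commutation relations by $(\det H)^2$, and the trace relation by
$(\det H)^{\deg\Phi}$. For $\deg\Phi\le T$ we obtain equations between
polynomials of degree at most $3R^2mT$. They hold at every good $\alpha$, so
they hold identically. Thus the $A_l$ commute over $K$, and
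$\tr\Phi(A_1,\dots,A_9)=\mu(\Phi)$ for $\deg\Phi\le T$.

Triangularize the $A_l$ simultaneously over $\Kb$, and let
$x_1,\dots,x_r\in\Kb^{\,9}$ be the tuples of diagonal entries. Then
$\mu(\Phi)=\sum_j\Phi(x_j)$ for $\deg\Phi\le T$. In particular $H=VV^{\top}$
with $V=(\Phi_i(x_j))_{i,j}$. So $V$ is invertible and the $x_j$ are distinct.
The set $Y=\{x_1,\dots,x_r\}$ satisfies~\eqref{eq:Y}.

Since $K$ is infinite, some $K$-linear combination $A$ of the $A_l$ has $r$
distinct eigenvalues. Its characteristic polynomial is then separable, and each
$A_l$ is a polynomial in $A$ over $K$. So the $x_j$ are obtained by evaluating
nine fixed polynomials over $K$ at the eigenvalues of $A$. This proves the last
sentence of the lemma. It also shows that each $K(x_j)$ has degree at most $R$
over $K$.

\emph{The points are edges of $\Bb$.} Let $v$ be a valuation, and let
$\Psi\in K[X_1,\dots,X_9]$ have degree at most three. We claim that
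\begin{equation}\label{eq:val}
v(\Psi(e))\ge0\ \text{ for all }e\in E(B)
\quad\Longrightarrow\quad
v(\Psi(x))\ge0\ \text{ for all }x\in Y .
\end{equation}
Put $w=2R^3m+1$, so that $3w+2R\le T$. By~\eqref{eq:Y},
\[
H':=\bigl(\mu(\Psi^w\Phi_i\Phi_j)\bigr)_{i,j}
=V\diag\bigl(\Psi(x_j)^w\bigr)V^{\top}.
\]
Hence the eigenvalues of $H^{-1}H'$ are the $\Psi(x_j)^w$. We bound the
entries of this matrix. If $v$ is finite, the entries of $\adj(H)$ and $H'$
have nonnegative valuation, and $v(\det H)\le2R^2m$. If $v$ is infinite, those
entries have valuation at least $-2r(r-1)m$ and $-2rm$ respectively, and
$v(\det H)\le0$. In both cases all entries of $H^{-1}H'$ have valuation at
least $-2R^2m$, and by the ultrametric inequality so do its eigenvalues.
Therefore $v(\Psi(x_j))\ge-2R^2m/w>-1/R$. A nonzero element of degree at most
$R$ over $K$ has as its valuation a fraction with denominator at most $R$. This
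proves~\eqref{eq:val}.

Write the nine variables as $(f,f',a)$. For finite $v$, apply~\eqref{eq:val} to
each variable, to $z^{-m}(\det f-1)$, and to the entries of
$z^{-m}(f'-fg_a)$, which have degree at most three. For infinite $v$, apply it
to $z^{1-R}a$ and to the entries of $z^{1-m}f$ and $z^{1-m}f'$. The conclusions
are exactly the conditions that define the edges of $\Bb$.
\end{proof}

\begin{lemma}\label{lem:p}
There is a constant $C=C(p)$ such that for every integer $R\ge4$, the space
$\ell_p^D$ with $D=\lfloor R^C\rfloor$ contains a $\sqrt{R/8}$-thick
$d$-regular graph with $\nu$ vertices, where $d\ge2^R$ and $\log(\nu d)\le R^C$.
\end{lemma}

\begin{proof}
Let $\sigma(y)=(y_\alpha)_{\alpha\in\F_q}$. This is a linear map to a space $Q$
of dimension $q^{10}$. View each table as a $0/1$ vector in $\ell_2^{q^9}$, and
let $\psi$ place these vectors, scaled by $q^{-1/p}$, in the $\ell_p$-sum of
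$q$ copies of that space. Then
\[
N(y)^p=\frac1q\sum_{\alpha\in\F_q}|y_\alpha|^{p/2},
\]
and $N(e)=1$ for every edge $e$. By Lemma~\ref{lem:girth} we may take $\rho=R$
in Lemma~\ref{lem:cover}. We verify $(*)$ for $\tau=\sqrt{R/2}$.

Suppose that $\partial y=b+b'$ and $N(y)\le\tau$. By Markov's inequality, at
least half of the tables have at most $R$ points. Moreover, \emph{every} table
satisfies
\begin{equation}\label{eq:max}
|y_\alpha|\le Rq^{2/p}.
\end{equation}
Let $Y$ be given by Lemma~\ref{lem:decode}.

Apply~\eqref{eq:Y} to polynomials in the four entries of the left endpoint. On
$y$, the sum of such a polynomial is its sum over the left vertices in $b+b'$.
At most $R+2$ matrices are involved, so interpolation shows that $\partial Y$
and $b+b'$ have the same left vertices. The same holds on the right. Since $Y$
is a forest by Lemma~\ref{lem:girth}, it is a path from $b$ to $b'$, possibly
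empty.

Every $K$-automorphism of $\Kb$ maps this path to itself and fixes $b$, so it
fixes each edge of the path. The coordinates of these edges are separable, so
they lie in $K\cap\OO=\F_q[z]$. Thus $Y$ is a path in $B$.

It remains to show that $\sigma(Y)=\sigma(y)$. By~\eqref{eq:Y},
$\mu_{y+Y}(\Phi)=0$ for all $\Phi$ of degree at most $T$. By~\eqref{eq:max},
each table of $y+Y$ has at most $Rq^{2/p}+R\le T$ points. If one of these
tables were nonempty, interpolation and~\eqref{eq:table} would give such a
$\Phi$ with $\mu_{y+Y}(\Phi)\ne0$. So all are empty, and $(*)$ holds.

Lemma~\ref{lem:cover} now gives a $\tau$-thick $q^R$-regular graph with at most
$2q^{4m}2^{q^{10}}$ vertices. By Figiel, Lindenstrauss and Milman~\cite{flm},
$\ell_2^i$ maps linearly into an $\ell_p$ space of dimension $O_p(i^{p/2})$
with each distance multiplied by a factor in $[1/2,1]$. We apply this to each
summand. All the claimed bounds follow, since $q$ is polynomial in $R$.
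\end{proof}

\begin{theorem}\label{thm:p}
For every $2<p<\infty$ there is a constant $c>0$ with the following property.
For all sufficiently large $n$ there is a set of $n$ points in $\ell_p^D$, with
$D\le\log n$, on which every Steiner network of dilation at most $(\log n)^c$
has at least $n\,2^{(\log n)^c}$ edges.
\end{theorem}

\begin{proof}
Take $R=\lfloor(\log n)^{1/C}\rfloor$ in Lemma~\ref{lem:p}. By
Lemma~\ref{lem:count}(a), dilation $\sqrt{R/8}/8$ requires $n2^R/4$ edges. Any
$c<1/(2C)$ will do.
\end{proof}

\section{Networks with $n-1+k$ edges}

The same thick graphs, with their edges subdivided, give lower bounds for
networks that are close to trees.

\begin{theorem}\label{thm:k}
For every $2\le p<\infty$ there are constants $c,L_0>0$ such that, if $k<n$ and
$L=\min\{D,\log k\}\ge L_0$, then
\[
\delta_{p,D}(n,k)\ge
\begin{cases}
2^{c\sqrt{\log L}}\cdot n/k&\text{if }p=2,\\
L^{c}\cdot n/k&\text{if }p>2.
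\end{cases}
\]
These bounds also hold for Steiner networks.
\end{theorem}

\begin{proof}
For $p=2$, use Lemma~\ref{lem:two} with $h=4$ and
$j=\lfloor\frac12\sqrt{\log L}\rfloor$. Then $M=2^{(j+4)(j+1)}\le\sqrt L$ for
large $L$. For $p>2$, use Lemma~\ref{lem:p} with $R=\lfloor L^{1/C}\rfloor$. In
both cases the graph fits in dimension $D$ and satisfies $\nu d\le k$. Its
thickness is $2^{\Omega(\sqrt{\log L})}$ and $L^{\Omega(1)}$, respectively.
Apply Lemma~\ref{lem:count}(b).
\end{proof}

For $p>2$ this is the right order of growth, up to the exponent.

\begin{corollary}
Fix $2<p<\infty$. If $k$ is sufficiently large, $k<n$ and $D\ge\log k$, then
\[
\delta_{p,D}(n,k)=(\log k)^{\Theta(1)}\cdot n/k .
\]
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{thm:k}. The upper bound combines two known
facts. In any metric, the greedy $t$-spanner has girth greater than
$t+1$~\cite{greedy}. A graph with $n$ vertices and $n+k$ edges, where
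$4\le k\le n$, has girth $O((n/k)\log k)$~\cite{bs}. So for a suitable
$t=O((n/k)\log k)$, the greedy $t$-spanner has at most $n-1+k$ edges.
\end{proof}

\section{Open problems}

The main question left by this paper is whether Euclidean networks of
near-linear size can need dilation $(\log n)^{\Omega(1)}$. The gap is now
between $2^{\Omega(\sqrt{\log\log n})}$ and $O(\sqrt{\log n})$. The proof of
Lemma~\ref{lem:p} needs $p>2$ only to reconcile~\eqref{eq:q}
with~\eqref{eq:max}. For $p=2$, a change confined to a single table can be
short and yet invisible to all the power sums that we control. Some other way
of excluding such changes would be needed.

For constant dilation, Theorem~\ref{thm:two} gives $2^{(\log n)^{\Omega(1)}}$
edges per point. This is still $n^{o(1)}$, so it does not answer the question
of Krauthgamer and Petruschka~\cite{kp26} whether constant dilation can be had
with $n^{1+o(1)}$ edges.

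Finally, we have not tried to optimize the exponent in Theorem~\ref{thm:p}. Our
exponent tends to zero as $p$ approaches $2$, and it would be interesting to
know the true exponent for any one value of $p$.

\end{document}
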